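\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.6em}{0.6em}\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Breakdown of large long water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that long irrotational gravity waves of large amplitude develop singularities in finite time, for the full Euler equations in two and three dimensions. For every nonconstant periodic velocity profile, if the Froude number is large and the wave is long enough, the lifespan is at most $1+o(1)$ times the breaking time of the inviscid Burgers equation. The initial surface may be flat. We also show that a mound of water spreading over a thin layer becomes singular, even if it starts from rest with arbitrarily small slope. The surface is allowed to overturn, so the singularity is not merely a loss of the graph property. The proofs rest on a monotonicity formula for the kinetic energy in the superlevel sets of the velocity potential. It shows that water whose potential exceeds the potential on the bed cannot be supported against gravity.
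\end{abstract}

\section{Introduction}

\textbf{Preliminaries.} We study a layer of ideal liquid of unit density in irrotational motion above a flat bed. Points are written $z=(x,y)$, where $y>0$ is the height above the bed and $x$ ranges over $\R^d$ or a $d$-dimensional torus, with $d=1$ or $2$. The fluid region $\Omega(t)$ is bounded by the bed $\{y=0\}$ and by a free surface $S(t)$, which does not meet the bed and moves with the fluid. The velocity potential $\phi$ and the pressure $P$ satisfy
\begin{equation}\label{euler}
\begin{gathered}
\Delta\phi=0,\qquad \phi_t+\tfrac12|\nabla\phi|^2+P+gy=0\qquad\text{in }\Omega(t),\\
\phi_y=0\quad\text{on }\{y=0\},\qquad P=0\quad\text{on }S(t),
\end{gathered}
\end{equation}
where $g>0$ is the acceleration of gravity. The energy is
\begin{equation}\label{energy}
E=\int_{\Omega(t)}\tfrac12|\nabla\phi|^2\,dz+g\int_{\Omega(t)\,\triangle\,\{0<y<h\}}|y-h|\,dz .
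\end{equation}
Here $\triangle$ is the symmetric difference. On $\R^d$ the number $h>0$ is the depth at infinity, and in the periodic case we put $h=0$.

By a \emph{classical solution} on $[0,T]$ we mean one for which $\Omega(t)$ has bounded height, $S(t)$ is a $C^1$ family of embedded $C^1$ surfaces, and $\phi$ is $C^2$ in $(t,z)$ up to the boundary. We do not require $S(t)$ to be a graph. On $\R^d$ we add the usual conditions at infinity: $S(t)$ is a graph $y=\eta(t,x)$ for large $|x|$, the functions $\eta-h$, $\phi+ght$, $\phi_t+gh$, $\nabla\phi$ tend to zero uniformly as $|x|\to\infty$, and $E$ is finite and conserved. The initial data have a height $H$, a length $L$ and a speed $U$:
\begin{equation}\label{data}
S(0)=\{y=H\rho(x/L)\},\qquad \phi(0,\cdot)=UL\,\Phi(x/L)\quad\text{on }S(0).
\end{equation}
The profiles $\rho>0$ and $\Phi$ are smooth functions on $\R^d$ or on $\T^d=\R^d/\mathbf Z^d$. The \emph{lifespan} $T_{\max}$ is the supremum of the $T$ for which a classical solution with these data exists on $[0,T]$. For the local existence theory see \cite{wu,lannes}.

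Whether a long wave must break is an old question. In shallow water theory a compressive front steepens until a shock forms \cite{stoker,lssw}. That theory is justified as $H/L\to0$ only while the front is gentle \cite{al,iguchi}. Once the front is steep, dispersion matters, and in the KdV equation it replaces the shock by a smooth train of oscillations led by solitary waves. Modulation theory and computations give similar undular bores for the Green--Naghdi system \cite{egs}. For the full equations, however, the height and speed of a solitary wave are limited by the depth \cite{at}. Lin \cite{lin} proved, under two numerically supported hypotheses, that linear instability sets in before the highest wave is reached, and computations show that this instability can end in breaking \cite{tdlp}. One therefore expects dispersion to be unable to regularize a wave that is too large for its depth. Lin \cite[Remark 2]{lin} asked how breaking in the full equations is related to breaking in the Whitham and Camassa--Holm equations, where it is forced by a large negative slope of the data \cite{seliger,ce,hur}. We prove a breakdown criterion of this kind for \eqref{euler} itself.

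\medskip
\textbf{Main results.} Let $\Phi$ be a nonconstant smooth function on $\T^d$. Its Hessian has a negative eigenvalue somewhere, and we define $T_*\in(0,\infty)$ by
\[
-1/T_*=\min_x\lambda_{\min}\big(\nabla^2\Phi(x)\big).
\]
This is the time at which the solution of $u_t+u\cdot\nabla u=0$, $u(0)=\nabla\Phi$, ceases to be smooth.

\begin{theorem}\label{thm1}
For every nonconstant $\Phi\in C^\infty(\T^d)$ and every $T>T_*$ there is $\varepsilon>0$ with the following property. If $1\le\rho\le2$ and
\begin{equation}\label{regime}
\frac{gH}{U^2}\le\varepsilon,\qquad \frac{U^2}{gL}\le\varepsilon,
\end{equation}
then the solution with data \eqref{data} has $T_{\max}\le T\,L/U$.
\end{theorem}

The first condition in \eqref{regime} says that the Froude number is large, and the second that the wave is long. No relation between the two small quantities is needed. For $d=1$, with $u_0(x)=U\Phi'(x/L)$, the conclusion reads
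\[
T_{\max}\le\frac{1+o(1)}{\max(-u_0')}.
\]
For example, a flat layer carrying the current $u_0=-U\sin(2\pi x/L)$ becomes singular by the time $(1+o(1))L/(2\pi U)$.

In the second theorem the wave is large in the sense that it is much higher than the surrounding water. No initial velocity is needed. We write $\beta^\pm=\max(\pm\beta,0)$.

\begin{theorem}\label{thm2}
Let $\beta_0,\Phi$ be smooth and compactly supported on $\R^d$, or smooth on $\T^d$. Suppose that $\beta_0(x_0)=0$ and $\nabla\beta_0(x_0)\ne0$ at some point $x_0$. For every $T>0$ there is $\varepsilon>0$ with the following property. If $U=\sqrt{gH}$, $h_0=h/H$ and
\[
H/L\le\varepsilon,\qquad h_0+\|\rho-h_0-\beta_0^+\|_{L^2\cap L^\infty}\le\varepsilon,
\]
then the solution with data \eqref{data} has $T_{\max}\le T\,L/\sqrt{gH}$.
\end{theorem}

One may take $\Phi=0$ and $\rho=\frac12\big(h_0+\beta_0+\sqrt{h_0^2+\beta_0^2}\,\big)$ on $\R^d$. With $H$ and a small $h_0$ fixed and $L\to\infty$, this is a localized mound at rest whose slope, curvature and higher derivatives are as small as we please. It is a smooth version of the dam break over a wet bed, where jets and breaking are seen in experiments \cite{scb}.

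Both theorems come from an a priori estimate that holds for all solutions. Its simplest case is the following.

\begin{theorem}\label{thm3}
Consider a classical solution on $[0,T]$ such that $\phi\le k$ on the bed at time $0$, where $k$ is a constant. If $0<\tau\le T$ and $g\tau^2\ge8h$, then
\[
\operatorname{vol}\Big\{z\in\Omega(T):\ \phi(T,z)>k+\frac{g^2\tau^3}{32}\Big\}\le\frac{32E}{g^2\tau^2}.
\]
\end{theorem}

\textbf{Comments and ideas of the proof.} The closest earlier results construct particular singular solutions. Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez \cite{turning} found waves that start as steep graphs and overturn. Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{splash} found waves whose surface touches itself in a splash, and Coutand and Shkoller \cite{cs} extended this to three dimensions. The data in these works are obtained by solving backwards for a short time from the final configuration; see \cite{structural} for the problem of reaching a splash from a graph. Luo and Yang \cite{ly} constructed three-dimensional flows in which a cavity collapses. Coutand \cite{coutand} used the fall of a heavy phase towards the bottom to prove breakdown in two-phase and fluid--body problems. In Theorems \ref{thm1} and \ref{thm2} the profiles are prescribed, the initial surface is far from self-contact, and Theorem \ref{thm1} covers every velocity profile. We know of no earlier result of this type for \eqref{euler}. On the other hand, like the breakdown theorem of Sideris for gases \cite{sideris}, our argument does not identify the singularity. It may be a splash or a loss of regularity.

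The proof compares two descriptions of the potential. Since $P\ge0$, the trace of $\phi$ on the bed is a subsolution of the Hamilton--Jacobi equation $\psi_t+\frac12|\nabla\psi|^2=0$, so it lies below the Hopf--Lax solution. Along a particle path, $\phi$ changes at the rate $\frac12|\nabla\phi|^2-P-gy$. Water that overruns other water thus tends to acquire a potential larger than the bed allows. Proposition \ref{prop} shows that, in a freely falling frame, the kinetic energy of such water is nondecreasing in time. Followed backwards, this water must then be nearly in free fall, and would have come from below the bed. So there is very little of it. No information on the shape of the surface is used.

It follows that overrunning water has to lose its excess potential through the term $P+gy$. At the edge of a mound this term is too small, which gives Theorem \ref{thm2}. In Theorem \ref{thm1} the contribution of $P$ is negligible, and potential energy is always accompanied by vertical kinetic energy. The energy released at the front is then shown to be insufficient.

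Several tools are taken from elsewhere. The positivity of the pressure is classical (compare \cite{wu,lannes}), and it was combined with virial identities in \cite{sideris2}. For integral identities of water waves see \cite{bo}. The bound on the pressure uses Serre's determinant inequality \cite{serre}, and we follow his application of it to gas dynamics. The relative energy method goes back to Dafermos \cite{dafermos}. The use of a convex envelope to replace a Burgers solution by a shock-free one with the same final state, together with the weight $T-t$, appears in work of Brenier \cite{brenier}.

Section 2 collects the basic identities. Section 3 contains the monotonicity formula and the proof of Theorem \ref{thm3}. In Section 4 we estimate the pressure, and in Section 5 we prove Theorems \ref{thm1} and \ref{thm2}. Two computations are left to the Appendix.

\section{Formulation in terms of the potential}

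We take $L$ and $U$ as the units of length and speed. This leaves \eqref{euler} unchanged, with $g,H,h$ replaced by $gL/U^2,H/L,h/L$. In Theorem \ref{thm1} the small quantities are then $1/g$ and $gH$. In Theorem \ref{thm2} we have $gH=1$, and $H$ is small.

We write $\nabla\phi=(u,v)$ with $u\in\R^d$, and
\[
D=\partial_t+\nabla\phi\cdot\nabla,\qquad K_w=\tfrac12|\nabla w|^2,\qquad K=K_\phi,\qquad dm=H^{-1}dz .
\]
Integrals against $dm$ are over $\Omega(t)$. The flow preserves $m$, so we may also regard $m$ as a fixed measure on the set of particles. Functions of $(t,x)$ are viewed as functions of $(t,z)$ independent of $y$.

By \eqref{euler},
\begin{equation}\label{Dphi}
D\phi=K-P-gy,\qquad D\nabla\phi=-\nabla P-ge_y .
\end{equation}
If $\xi(t,z)$ is a $C^1$ vector field that is tangent to the bed and has bounded support in the fluid, an integration by parts gives
\begin{equation}\label{momentum}
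\frac{d}{dt}\int\nabla\phi\cdot\xi\,dm=\int\big(\nabla\phi\cdot D\xi+P\dv\xi-g\,\xi\cdot e_y\big)\,dm .
\end{equation}
Let $\Psi(t,x)$ be a smooth solution of
\begin{equation}\label{HJ}
\Psi_t+\tfrac12|\nabla\Psi|^2=0,
\end{equation}
and put $w=\phi-\Psi$ and $q=u-\nabla\Psi$. Then \eqref{Dphi} gives
\begin{equation}\label{Dw}
Dw=K_w-P-gy
\end{equation}
and $D(K_w+gy)=-\nabla w\cdot\nabla P-\nabla^2\Psi(q,q)$. In the periodic case it follows that
\begin{equation}\label{relative}
\frac d{dt}\int(K_w+gy)\,dm=-\int\big(P\Delta\Psi+\nabla^2\Psi(q,q)\big)\,dm .
\end{equation}
For $\Psi=0$ this is the conservation of energy.

Let
\[
\psi(t,x)=\min_{x'\in\R^d}\Big(\Phi(x')+\frac{|x-x'|^2}{2t}\Big)
\]
be the Hopf--Lax solution of \eqref{HJ} with data $\Phi$. It is Lipschitz, it has the semigroup property, and it equals the smooth solution until characteristics cross \cite[Chapter 3]{evans}.

\begin{lemma}\label{basic}
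(i) We have $P\ge0$. Hence $\phi_t+\frac12|u|^2\le0$ on the bed.

(ii) Let $\Phi$ be periodic or compactly supported, and let $\rho\le M$. There is $C_0=C_0(\Phi,M)>0$ such that
\begin{equation}\label{initial}
|\phi-\Phi|\le C_0H^2,\qquad\int K_{\phi-\Phi}\,dm\le C_0H^2\qquad\text{at }t=0,
\end{equation}
and
\begin{equation}\label{bed}
\phi(t,x,0)\le\psi(t,x)+C_0H^2\qquad\text{for all }t .
\end{equation}
\end{lemma}

\begin{proof}
(i) Since $\phi_t$ is harmonic, $\Delta P=-\sum_{i,j}(\partial_i\partial_j\phi)^2\le0$. On the bed $P_y=-g<0$, so $P$ has no minimum there. Also $P=0$ on $S(t)$, and $\liminf P\ge0$ at infinity. The minimum principle gives $P\ge0$.

(ii) At $t=0$ the function $w=\phi-\Phi$ satisfies $\Delta w=-\Delta\Phi$. It vanishes on $S(0)$ and at infinity, and $w_y=0$ on the bed. Comparison with $\pm\frac12\|\Delta\Phi\|_\infty(M^2H^2-y^2)$ gives the first bound in \eqref{initial}. The identity $\int|\nabla w|^2dm=\int w\Delta\Phi\,dm$ gives the second. Along a straight line on the bed traversed with velocity $c$, the derivative of $\phi$ is at most $c\cdot u-\frac12|u|^2\le\frac12|c|^2$. Integrating from $(0,x')$ to $(t,x)$ gives \eqref{bed}.
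\end{proof}

\section{Properties of the superlevel sets of the potential}

Consider a classical solution on an interval $I=[t_1-\tau,t_1]$. Let $\Psi$ be a smooth solution of \eqref{HJ} on $I$ whose Hessian has operator norm at most $N$. Put
\begin{equation}\label{falling}
r=t_1-t,\qquad w=\phi-\Psi-gry-\tfrac16g^2r^3 .
\end{equation}
When $\Psi$ is constant, $w$ is the potential in the freely falling frame that is at rest at time $t_1$.

\begin{proposition}\label{prop}
Suppose that, for $t\in I$, we have $\phi\le\Psi$ on the bed and the set $\{\phi>\Psi\}$ is uniformly bounded. Define
\[
\mathcal K=e^{2N\tau}\Big(\int_{\Omega(t_1)}K_{\phi-\Psi}\,dm+\int_I\!\int P|\Delta\Psi|\,dm\,dt\Big).
\]
Then for all $t\in I$ and $\lambda>0$,
\begin{gather}
\int_{\{w>0\}}K_w\,dm\le\mathcal K,\label{mono1}\\
\int_I\!\int_{\{0<w<\lambda\}}K_w^2\,dm\,dt\le\lambda\mathcal K,\label{mono2}\\
\int_{\Omega(t_1)\cap\{y\le g\tau^2/4\}}\min\Big\{(\phi-\Psi)^+,\frac{g^2\tau^3}{32}\Big\}\,dm\le\tau\mathcal K.\label{mono3}
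\end{gather}
\end{proposition}

\begin{proof}
The function $\Sigma=\Psi+gry+\frac16g^2r^3$ satisfies $\Sigma_t+\frac12|\nabla\Sigma|^2+gy=0$ and $\nabla^2\Sigma=\nabla^2\Psi$. Gravity therefore cancels in the equations for $w=\phi-\Sigma$:
\begin{equation}\label{Dfall}
Dw=K_w-P,\qquad DK_w=-\nabla w\cdot\nabla P-\nabla^2\Psi(\nabla w,\nabla w).
\end{equation}
Let $f:\R\to[0,1]$ be smooth and nondecreasing, with $f=0$ on $(-\infty,0]$. Since $w\le\phi-\Psi$, the function $f(w)$ has bounded support and vanishes on the bed. As $P=0$ on the surface and $\Delta w=-\Delta\Psi$,
\[
-\int f(w)\nabla w\cdot\nabla P\,dm=\int P\big(2f'(w)K_w-f(w)\Delta\Psi\big)\,dm .
\]
Together with \eqref{Dfall} this gives the monotonicity formula
\begin{equation}\label{mono}
\begin{split}
\frac d{dt}\int f(w)K_w\,dm={}&\int f'(w)K_w(K_w+P)\,dm\\
&-\int f(w)\big(P\Delta\Psi+\nabla^2\Psi(\nabla w,\nabla w)\big)\,dm .
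\end{split}
\end{equation}
We use $P\ge0$ and $|\nabla^2\Psi(\nabla w,\nabla w)|\le2NK_w$, multiply by $e^{2N(\tau-r)}$, and integrate from $t$ to $t_1$. The result is
\[
\int_{\Omega(t)}f(w)K_w\,dm+\int_t^{t_1}\!\!\int f'(w)K_w^2\,dm\,dt\le\mathcal K .
\]
Letting $f$ approach the indicator of $(0,\infty)$, and then the function $\min(w^+/\lambda,1)$, we obtain \eqref{mono1} and \eqref{mono2}.

For each particle let $j=\int_I1_{\{w>0\}}K_w\,dt$, the integral being taken along its path. By \eqref{mono1}, $\int j\,dm\le\tau\mathcal K$. Consider a particle with $w>0$ and $y\le g\tau^2/4$ at time $t_1$. If $w$ vanishes on its path at some time in $I$, we integrate $Dw\le K_w$ from the last such time and find $j\ge w(t_1)=(\phi-\Psi)(t_1)$. Otherwise $w>0$ on the whole path. Since $w_y=v-gr$ and the particle was above the bed at time $t_1-\tau$,
\[
\int_Iw_y\,dt=y(t_1)-y(t_1-\tau)-\tfrac12g\tau^2\le-\tfrac14g\tau^2 .
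\]
The Cauchy--Schwarz inequality then gives $j\ge g^2\tau^3/32$. In both cases $j$ dominates the integrand in \eqref{mono3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By Lemma \ref{basic}(i), $\phi\le k$ on the bed at all times. On $\R^d$ the conditions at infinity give $k\ge0$, and they show that $\{\phi>k'\}$ is bounded for each $k'>k$. Apply \eqref{mono3} with $\Psi=k'$ and $t_1=T$, and let $k'\downarrow k$. The part of the set in Theorem \ref{thm3} where $y\le g\tau^2/4$ has volume at most $32/(g^2\tau^2)$ times the kinetic energy. On the remaining part $g(y-h)\ge g^2\tau^2/8$, so its volume is at most $8/(g^2\tau^2)$ times the potential energy.
\end{proof}

\section{Estimates of the pressure for long waves}

The first estimate says that the pressure is negligible at large Froude number, whatever the shape of the surface.

\begin{lemma}\label{smallP}
Consider a periodic classical solution on $[0,T]$ with $1\le\rho\le2$, $g\ge1$ and $gH\le1$. Then, with $C=C(\Phi,T)$,
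\[
\int_0^T\!\!\int P\,dm\,dt\le C(gH)^{1/(d+1)}.
\]
\end{lemma}

\begin{proof}
By \eqref{initial} and conservation of energy, $\int(1+K+gy)\,dm\le C$. Since $Dy=v$, also $\|y\|_{L^2(m)}\le C$. Taking $\xi=ye_y$ in \eqref{momentum} gives $\int_0^T\!\int P\,dm\,dt\le C$. The balance of vertical momentum,
\[
\frac d{dt}\int v\,dm=\frac1H\int_{\T^d}P(t,x,0)\,dx-g\int dm,
\]
shows that $H^{-1}\int_0^T\!\int_{\T^d}P(t,x,0)\,dx\,dt\le Cg$.

We use the following case of \cite[Theorem 2.3]{serre}. Let $A$ be a bounded, compactly supported field of positive semidefinite symmetric $n\times n$ matrices on $\R^n$. Suppose that the divergence of its $i$th row is a measure of total mass at most $a_i>0$. Then
\[
\int(\det A)^{1/(n-1)}\le C_n(a_1+\dots+a_n)^{n/(n-1)}.
\]
Let $W=\operatorname{diag}(1/a_i)$. The rows of $(\det W)^{-1}WA(W^{-1}\cdot)W$ have divergences of mass at most $1$. Applying the inequality to this field, we get
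\begin{equation}\label{serre}
\int(\det A)^{1/(n-1)}\le C_n'(a_1\cdots a_n)^{1/(n-1)}.
\end{equation}
Extend the solution periodically, and fix $0\le\chi\in C_c^\infty(\R^d)$ equal to $1$ on a period cell. In the $n=d+2$ variables $(t,x,y)$ let
\[
A=\frac{\chi(x)}H\begin{pmatrix}1&\nabla\phi^{\mathsf T}\\ \nabla\phi&\nabla\phi\otimes\nabla\phi+P\,\mathrm{Id}\end{pmatrix}
\qquad\text{for }0<t<T,\ z\in\Omega(t),
\]
and $A=0$ elsewhere. Then $A\ge0$, and $\det A=(\chi/H)^{d+2}P^{d+1}$ in the fluid.

The free surface does not contribute to the divergence of $A$, because it moves with the fluid and $P=0$ on it. The contributions of $\nabla\chi$ and of the times $0$ and $T$ have mass at most $C$. What remains is gravity and the pressure on the bed. These have mass at most $Cg$ and occur only in the last row. Thus \eqref{serre} gives $H^{-1/(d+1)}\int_0^T\!\int P\,dm\,dt\le Cg^{1/(d+1)}$.
\end{proof}

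The second estimate is a weak form of the hydrostatic law. From now on, fix a smooth function $a$ on $[0,\infty)$ with
\[
a(y)=y\ \text{ for }y\le1,\qquad0\le a'\le1,\qquad a\le2 .
\]

\begin{lemma}\label{hydro}
Consider a classical solution on $[0,T]$, where $T\le1$, $\rho\le M$ and $MH\le\frac12$. Let $Q$ be a compact set of horizontal positions, and let $\bar u(t,x)$ be a horizontal vector field with $|\bar u|\le M$. Suppose that on $[0,T]$
\[
m\{x\in Q\}\le M,\qquad\int\big(|u-\bar u|^2+v^2+gy\,1_{\{y>1\}}\big)\,dm\le R\le M .
\]
Then every $C^1$ function $\chi(t,x)$ that vanishes for $x\notin Q$ satisfies
\[
\int_0^T\!\!\int\chi\,(P-gy)\,dm\,dt\le C(M)\,\|\chi\|_{C^1}(TR+H).
\]
\end{lemma}

\begin{proof}
Let $b=\chi a(y)+\|\chi\|_\infty(y-a(y))$. Then $b$ vanishes on the bed and has bounded support in the fluid, and
\[
\chi\le b_y\le\|\chi\|_\infty,\qquad0\le b-\chi y\le2\|\chi\|_\infty\,y\,1_{\{y>1\}} .
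\]
Since $P\ge0$, it suffices to bound $\int_0^T\!\int(b_yP-gb)\,dm\,dt$. By \eqref{momentum} with $\xi=be_y$, this equals
\begin{equation}\label{hyd1}
\Big[\int vb\,dm\Big]_0^T-\int_0^T\!\!\int\Big(b_yv^2+av\,(u-\bar u)\cdot\nabla\chi+av\,(\chi_t+\bar u\cdot\nabla\chi)\Big)\,dm\,dt .
\end{equation}
The first two terms in the double integral contribute at most $C\|\chi\|_{C^1}TR$. The function $(y-MH)^+$ vanishes in $\Omega(0)$, so its norm in $L^2(m)$ is at most $T\sqrt R$ on $[0,T]$. Hence
\[
\big\|y\,1_{\{x\in Q\}\cup\{y>1\}}\big\|_{L^2(m)}\le C(T\sqrt R+H).
\]
Both $|b|$ and $a|\chi_t+\bar u\cdot\nabla\chi|$ are bounded by $C\|\chi\|_{C^1}\,y\,1_{\{x\in Q\}\cup\{y>1\}}$. The Cauchy--Schwarz inequality now bounds the remaining terms of \eqref{hyd1}.
\end{proof}

\section{Fast particles and proof of main results}

In proving Theorem \ref{thm1} we may decrease $T$, so we assume $T_*<T<\frac54T_*$. Put
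\[
t_0=\tfrac45T<T_*,\qquad s=T-t_0 .
\]
If the theorem fails, there is a sequence of periodic classical solutions on $[0,T]$ with
\begin{equation}\label{sequence}
1\le\rho\le2,\qquad g\to\infty,\qquad gH\to0 .
\end{equation}
We omit the index of the sequence. The symbol $o(1)$ denotes a quantity that tends to zero along it when all other parameters are fixed. By conservation of energy and Lemma \ref{smallP},
\begin{equation}\label{bounds}
\int(1+K+gy)\,dm\le C,\qquad\int_0^T\!\!\int P\,dm\,dt=o(1).
\end{equation}

Two lemmas are needed. The first provides a smooth flow with which to compare the solution after time $t_0$. It is proved in the Appendix.

\begin{lemma}\label{envelope}
There is a function $\delta\in C^1(\T^d)$, not identically zero, with
\begin{equation}\label{delta}
\tfrac s2|\nabla\delta|^2\le\tfrac54\,\delta,
\end{equation}
and with the following property. For every $\nu>0$ there is a smooth solution $\Psi$ of \eqref{HJ} on $[t_0,T]\times\T^d$ such that
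\[
\|\psi(t_0)-\Psi(t_0)-\delta\|_{C^1}\le\nu,\qquad\Psi(T)>\psi(T),\qquad(T-t)\nabla^2\Psi\ge-\mathrm{Id}.
\]
\end{lemma}

A vanishing amount of very fast water could carry a fixed share of the energy. The second lemma shows that such water exerts no net horizontal force on the rest. Fix a smooth function $\theta:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\begin{lemma}\label{fast}
Fix $\tau\in(0,s)$ and put
\[
\Lambda=g^2\tau^3,\qquad\omega=\theta(\phi/\Lambda)\,\theta(y/\sqrt g).
\]
Along the sequence \eqref{sequence} we have $\sup_tm\{\omega\ne1\}=o(1)$. Moreover, for every smooth horizontal vector field $\xi(t,x)$,
\[
\int_{t_0}^T\!\!\int(1-\omega)\,u\cdot(u\cdot\nabla)\xi\,dm\,dt=o(1).
\]
\end{lemma}

We postpone its proof to the end of this section.

\medskip
\begin{proof}[Proof of Theorem \ref{thm1}]
\emph{Step 1: the solution up to time $t_0$.} On $[0,t_0]$ the function $\psi$ is smooth. By \eqref{relative}, \eqref{initial}, \eqref{bounds} and Gronwall's inequality,
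\begin{equation}\label{early}
\sup_{0\le t\le t_0}\int(K_{\phi-\psi}+gy)\,dm=o(1).
\end{equation}
Since $D(\phi-\psi)\ge-P-gy$ by \eqref{Dw}, it follows that
\begin{equation}\label{earlyphase}
\int_{\Omega(t_0)}(\phi-\psi)^-\,dm=o(1).
\end{equation}
Let $X(t)$ be the horizontal position of a particle. Both $X$ and the characteristic $X(0)+t\nabla\Phi(X(0))$ solve $\dot X=\nabla\psi(t,X)$, the former up to the error $u-\nabla\psi$. By \eqref{early} their difference at time $t_0$ tends to zero in $L^2(m)$. As $\rho\ge1$ and $\delta\ge0$,
\begin{equation}\label{J}
J:=\int_{\Omega(t_0)}\delta\,dm\ge c_0+o(1),\qquad c_0:=\int_{\T^d}\delta\big(x+t_0\nabla\Phi(x)\big)\,dx .
\end{equation}
Here $c_0>0$, because $x\mapsto x+t_0\nabla\Phi(x)$ is a diffeomorphism of $\T^d$.

\emph{Step 2: the excess potential must be lost.} Fix $\nu\in(0,1)$, take $\Psi$ from Lemma \ref{envelope}, and put $w=\phi-\Psi$ and $q=u-\nabla\Psi$. Constants $C$ below do not depend on $\nu$ or $\tau$, and constants $C_\nu$ do not depend on $\tau$.

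For small $\tau$ we have $\Psi>\psi$ on $[T-\tau,T]$. By \eqref{bed}, Proposition \ref{prop} applies on this interval far enough along the sequence, with $\mathcal K\le C_\nu$. By \eqref{bounds}, $m\{y>g\tau^2/4\}\le C/(g^2\tau^2)$. So \eqref{mono3} gives
\begin{equation}\label{final}
\int_{\Omega(T)}\min(w^+,3\Lambda)\,dm\le96\,\tau\mathcal K+C\tau\le C_\nu\tau .
\end{equation}
We now fix $\tau$ so small that $C_\nu\tau\le\nu$, and take $\omega$ as in Lemma \ref{fast}.

Far enough along the sequence, $\delta\le3\Lambda$ everywhere, and $w<3\Lambda$ wherever $\omega>0$. By \eqref{Dw}, on each particle path and for almost every $t$,
\[
D\min(w,3\Lambda)=1_{\{w<3\Lambda\}}(K_w-P-gy)\ge\tfrac12\omega|q|^2-P-gy .
\]
At time $t_0$ we have $\min(w,3\Lambda)\ge\delta-\nu-(\phi-\psi)^-$. Hence each particle satisfies
\begin{equation}\label{path}
\delta(X(t_0))+\frac12\int_{t_0}^T\omega|q|^2\,dt\le\int_{t_0}^Tgy\,dt+Z,
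\end{equation}
where
\[
Z=\min(w^+,3\Lambda)\big|_{t=T}+\nu+(\phi-\psi)^-\big|_{t=t_0}+\int_{t_0}^TP\,dt\ \ge0 .
\]
By \eqref{bounds}, \eqref{earlyphase} and \eqref{final}, $\int Z\,dm\le C\nu+o(1)$. Define
\[
\mathcal D=\frac12\int_{t_0}^T\!\!\int\omega|q|^2\,dm\,dt,\qquad
\mathcal B=\frac12\int_{t_0}^T\!\!\int v^2\,dm\,dt,\qquad
\mathcal V=\int_{t_0}^T\!\!\int gy\,dm\,dt .
\]
Integrating \eqref{path} over all particles gives
\begin{equation}\label{ineq1}
J+\mathcal D\le\mathcal V+C\nu+o(1).
\end{equation}

\emph{Step 3: this requires vertical motion.} On each path,
\[
\sup_ty^{3/2}\le(2H)^{3/2}+\frac32\int_0^T\sqrt y\,|v|\,dt,
\]
and the $m$-integral of the last term is at most $Cg^{-1/2}$. So the particles that ever rise above the height $\nu$ have measure $o(1)$. For all the others $y=a_\nu(y)$ at all times, where $a_\nu(y)=\nu a(y/\nu)$. Integrating \eqref{path} over these other particles gives
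\[
J\le\int_{t_0}^T\!\!\int g\,a_\nu(y)\,dm\,dt+C\nu+o(1).
\]
By \eqref{momentum} with $\xi=a_\nu(y)e_y$, the double integral equals
\[
\int_{t_0}^T\!\!\int a_\nu'(y)(v^2+P)\,dm\,dt-\Big[\int a_\nu(y)\,v\,dm\Big]_{t_0}^T .
\]
Since $0\le a_\nu'\le1$ and $0\le a_\nu\le2\nu$, we conclude that
\begin{equation}\label{ineq2}
J\le2\mathcal B+C\nu+o(1).
\end{equation}

\emph{Step 4: the energy does not suffice.} Let $R(t)=\int(K_w+gy)\,dm$. By \eqref{early}, Lemma \ref{envelope} and \eqref{delta},
\[
sR(t_0)\le\frac s2\int_{\Omega(t_0)}|\nabla\delta|^2\,dm+C\nu+o(1)\le\tfrac54J+C\nu+o(1).
\]
By \eqref{relative},
\[
\int_{t_0}^TR\,dt=sR(t_0)-\int_{t_0}^T\!\!\int(T-t)\big(P\Delta\Psi+\nabla^2\Psi(q,q)\big)\,dm\,dt .
\]
The pressure term is $o(1)$. In the last term we may insert the factor $\omega$ at the cost of $o(1)$. Indeed, for the part quadratic in $u$ this is Lemma \ref{fast} with $\xi=(T-t)\nabla\Psi$. The remaining part is bounded by $C_\nu(1+|u|)$, and $m\{\omega\neq1\}=o(1)$. Since $(T-t)\nabla^2\Psi\ge-\mathrm{Id}$, we obtain
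\begin{equation}\label{ineq3}
\mathcal D+\mathcal B+\mathcal V\le\int_{t_0}^TR\,dt\le\tfrac54J+2\mathcal D+C\nu+o(1).
\end{equation}
Adding \eqref{ineq1} and \eqref{ineq3} gives $\mathcal B\le\frac14J+C\nu+o(1)$. Then \eqref{ineq2} gives $J\le C\nu+o(1)$. For small $\nu$ this contradicts \eqref{J}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We may take $T$ small, depending on $\beta_0$ and $\Phi$. Suppose that there is a sequence of classical solutions on $[0,T]$ with
\[
g=1/H\to\infty,\qquad h_0+\|\rho-h_0-\beta_0^+\|_{L^2\cap L^\infty}\to0 .
\]
In this proof the constants $c,C>0$ depend only on $\beta_0$ and $\Phi$. Let $Q$ be the whole torus, or a closed ball whose interior contains the supports of $\beta_0$ and $\Phi$.

\emph{Step 1: an approximate shallow water solution.} Put
\[
\zeta=\Phi-t\big(\beta_0+\tfrac12|\nabla\Phi|^2\big)+\sum_{j=2}^{11}t^j\zeta_j(x),
\]
\[
\beta=-\zeta_t-\tfrac12|\nabla\zeta|^2,\qquad\kappa=\beta_t+\dv(\beta\nabla\zeta).
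\]
Then $\beta(0)=\beta_0$. The coefficient of $t^{j-2}$ in $\kappa$ is $-j(j-1)\zeta_j$ plus an expression in the earlier coefficients. We can therefore choose smooth $\zeta_j$, supported in $Q$, so that $|\kappa|\le Ct^{10}$ for $t\le1$. No sign condition on $\beta$ is involved.

\emph{Step 2: the solution stays close to it.} Put $Y=gy$, so that $dm=dx\,dY$. Let $\Omega_x$ be the vertical section of $\Omega(t)$ above $x$ in the variable $Y$, and let $\ell(t,x)$ be its length. For $\alpha\in\R$ define
\begin{equation}\label{e}
e_\alpha=\int_{\Omega_x\triangle(0,\alpha^+)}|Y-\alpha|\,dY=\int_{\Omega_x}(Y-\alpha)\,dY+\tfrac12(\alpha^+)^2 .
\end{equation}
The first expression shows that
\begin{equation}\label{ebounds}
(\ell-\alpha^+)^2\le2e_\alpha,\qquad\int_{\Omega_x\cap\{Y>2\alpha^+\}}Y\,dY\le2e_\alpha .
\end{equation}
The conserved energy is $E/H=\int K\,dm+\int e_{h_0}dx\le C$. In particular $\int_Q\ell\,dx\le C$. Let $q=u-\nabla\zeta$ and
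\[
R(t)=\int K_{\phi-\zeta}\,dm+\int_Qe_\beta\,dx+\int_{Q^c}e_{h_0}\,dx,\qquad\bar R=\sup_{[0,T]}R .
\]
By \eqref{e}, $R=\tilde R+O(h_0)$, where
\[
\tilde R=\frac EH+\int\big(\tfrac12|\nabla\zeta|^2-u\cdot\nabla\zeta-\beta\big)\,dm+\frac12\int(\beta^+)^2dx .
\]
Thus $\bar R\le C$. The assumptions on $\rho$ and \eqref{initial} give $R(0)=o(1)$. We show in the Appendix that
\begin{equation}\label{Rprime}
\begin{split}
\tilde R'={}&-\int\nabla^2\zeta(q,q)\,dm-\int e_\beta\,\Delta\zeta\,dx\\
&-\int(P-gy)\Delta\zeta\,dm+\int(\beta^+-\ell)\,\kappa\,dx .
\end{split}
\end{equation}
By \eqref{ebounds}, for large $g$ the hypotheses of Lemma \ref{hydro} hold with $\bar u=\nabla\zeta$ and with $2\bar R$ in place of $R$. We apply that lemma with $\chi=-\Delta\zeta$ on each interval $[0,t]$. The other three terms in \eqref{Rprime} are at most $C(R+t^{20})$. Hence $\bar R\le CT\bar R+CT^{21}+o(1)$. If $T$ is small, then far enough along the sequence
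\begin{equation}\label{Rsmall}
\bar R+H\le CT^{21}.
\end{equation}

\emph{Step 3: water near the edge gains potential.} Let $\sigma=T^3$, and define $\gamma$ by $\dot\gamma=\nabla\zeta(t,\gamma)$, $\gamma(0)=x_0$. Along this curve $\frac d{dt}\beta=\kappa-\beta\Delta\zeta$, so $|\beta(t,\gamma(t))|\le Ct^{11}$.

Since $\nabla\beta_0(x_0)\ne0$, the particles that start with $|x-x_0|\le\sigma$ have measure at least $c\sigma^{d+1}\ge cT^9$. We discard those for which $\int_0^T|q|\,dt>\sigma$. By \eqref{Rsmall} they have measure at most $CT^{15}$. By Gronwall's inequality the horizontal positions of the others satisfy $|X(t)-\gamma(t)|\le C_1\sigma$ on $[0,T]$.

Choose a cutoff $0\le\chi\le1$ that equals $1$ for $|x-\gamma(t)|\le C_1\sigma$ and vanishes for $|x-\gamma(t)|\ge2C_1\sigma$, with $\|\chi\|_{C^1}\le C/\sigma$. On its support $\beta^+\le C\sigma$, so \eqref{ebounds} gives $\int\chi gy\,dm\le2\bar R+C\sigma^{d+2}$. By Lemma \ref{hydro} and \eqref{Rsmall},
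\[
\int_0^T\!\!\int\chi\,(P+gy)\,dm\,dt\le CT\sigma^{d+2}+CT^{18}\le CT\sigma^{d+2}.
\]
By Chebyshev's inequality, the remaining particles contain a set $\mathcal A$ with $m(\mathcal A)\ge c\sigma^{d+1}$ on which
\[
\int_0^T(P+gy)\,dt\le CT\sigma=CT^4 .
\]
For small $T$, the function $\Psi=\psi+C_0H^2$ is a smooth solution of \eqref{HJ} on $[0,T]$, and $\nabla(\zeta-\Psi)=-t\nabla\beta_0+O(t^2)$. So the particles in $\mathcal A$ satisfy
\[
\int_0^T|\nabla(\phi-\Psi)|\,dt\ge\tfrac12|\nabla\beta_0(x_0)|\,T^2-CT^3\ge cT^2 .
\]
By \eqref{Dw}, \eqref{initial} and the Cauchy--Schwarz inequality,
\begin{equation}\label{gain}
(\phi-\Psi)\big|_{t=T}\ge cT^3-CT^4-2C_0H^2\ge\tfrac c2T^3\qquad\text{on }\mathcal A,
\end{equation}
provided that $T$ is small. We now fix $T$.

\emph{Step 4: contradiction.} By \eqref{bed}, $\phi\le\Psi$ on the bed. Outside the support of $\Phi$ we have $\Psi=C_0H^2>0$, so $\{\phi>\Psi\}$ is bounded. Lemma \ref{hydro}, with a fixed cutoff equal to $1$ on that support, gives $\int_0^T\!\int P|\Delta\Psi|\,dm\,dt\le C$. Thus Proposition \ref{prop} applies with $t_1=T$, $\tau=g^{-1/2}$ and $\mathcal K\le C$. It gives
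\[
\int_{\Omega(T)\cap\{y\le1/4\}}\min\big\{(\phi-\Psi)^+,\sqrt g/32\big\}\,dm\le Cg^{-1/2}.
\]
The energy bound gives $m\{y>\frac14\}\le C/g$. As $g\to\infty$, these two estimates contradict \eqref{gain} and $m(\mathcal A)\ge c\sigma^{d+1}$.
\end{proof}

We add two remarks on the scope of these results.

\begin{remark}
The breakdown persists under perturbations that are small only in weak norms. The proofs use \eqref{initial} only through the fact that the bounds in it tend to zero, and they use no derivative of $\rho$. So the conclusions are unchanged if, in the units of Section 2, we perturb the initial potential by a small amount in $L^\infty$ and its gradient by a small amount in $L^2(m)$. Moreover, the profiles $\beta_0^+$ are dense, in the norm of $L^2\cap L^\infty$, among the nonnegative functions $b\in C_c^\infty$. To see this, take $\beta_0=b-\alpha\chi$, where $\alpha>0$ is a small regular value of $b\not\equiv0$ and $\chi$ is a cutoff equal to $1$ on the support of $b$. Hence, for an open dense set of mounds $b$, the data $\rho=h_0+b$, $\Phi=0$ lead to a singularity whenever $h_0$ and $H/L$ are small enough.
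\end{remark}

\begin{remark}
Some largeness assumption is to be expected, since small long waves follow the KdV equation beyond the time at which shallow water theory predicts a shock \cite{sw}. Our thresholds $\varepsilon$ are not explicit. We do not prove a matching lower bound on $T_{\max}$ in Theorem \ref{thm1}, although \eqref{early} shows that before $T_*$ the solution follows the Burgers flow for as long as it exists. Nor do the theorems decide whether a small perturbation of one of the unstable solitary waves of \cite{lin} breaks down.
\end{remark}

We return to the lemma on fast particles.

\medskip
\begin{proof}[Proof of Lemma \ref{fast}]
Constants in this proof may depend on $\tau$ and $\xi$. Since $D\phi\le K$, we have $\int\phi^+dm\le C$. Together with \eqref{bounds} this gives
\[
m\{\omega\ne1\}\le C/\Lambda+Cg^{-3/2}=o(1).
\]

We first estimate the velocity in the layer $\mathcal L=\{\Lambda\le\phi\le2\Lambda,\ y\le2\sqrt g\}$. By \eqref{bed}, far enough along the sequence $\phi\le k:=1+\max|\Phi|$ on the bed. Cover $[t_0,T]$ by a fixed finite number of intervals $I\subset[0,T]$ of length $\tau$. On each of them define $w$ by \eqref{falling} with $\Psi=k$, so that $\mathcal K\le C$. In $\mathcal L$, for large $g$,
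\[
2\Lambda>w\ge\tfrac56\Lambda-k-2\tau g^{3/2}>0 .
\]
Moreover $K\le2K_w+g^2\tau^2$. Multiplying by $K$ and using $2KK_w\le\frac12K^2+2K_w^2$, we find $K^2\le4K_w^2+2g^2\tau^2K$. By \eqref{mono2} with $\lambda=2\Lambda$, and then by the Cauchy--Schwarz inequality and \eqref{bounds},
\begin{equation}\label{cubic}
\int_{t_0}^T\!\!\int_{\mathcal L}K^2\,dm\,dt\le Cg^2,\qquad\int_{t_0}^T\!\!\int_{\mathcal L}K^{3/2}\,dm\,dt\le Cg .
\end{equation}

Now regard $\omega$ as a function of the two variables $\phi$ and $y$. Then
\[
D\omega=\omega_\phi\,(K-P-gy)+\omega_yv,\qquad\xi\cdot\nabla\omega=\omega_\phi\,u\cdot\xi .
\]
Apply \eqref{momentum} to the field $(1-\omega)\xi$. The two terms containing $P\omega_\phi$ cancel, and we obtain
\begin{equation}\label{fastmom}
\begin{split}
\frac d{dt}\int(1-\omega)\,u\cdot\xi\,dm={}&\int(1-\omega)\big(u\cdot(u\cdot\nabla)\xi+u\cdot\xi_t+P\dv\xi\big)\,dm\\
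&-\int(u\cdot\xi)\big(\omega_\phi\,(K-gy)+\omega_yv\big)\,dm .
\end{split}
\end{equation}
Here $|\omega_\phi|\le Cg^{-2}1_{\mathcal L}$ and $|\omega_y|\le Cg^{-1/2}$, and $gy\le2g^{3/2}$ in $\mathcal L$. By \eqref{cubic}, the time integral of the last line of \eqref{fastmom} is $O(g^{-1/2})$. The pressure term contributes $o(1)$ by \eqref{bounds}. Finally, $\int(1-\omega)|u|\,dm=o(1)$ uniformly in $t$. Integrating \eqref{fastmom} over $[t_0,T]$ proves the lemma.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{envelope}]
On $\R^d$ let $G(x)=s\psi(t_0,x)+\frac12|x|^2$. By the method of characteristics, the eigenvalues of $\nabla^2G$ are the numbers
\[
1+\frac{s\lambda}{1+t_0\lambda}=\frac{1+T\lambda}{1+t_0\lambda},
\]
where $\lambda$ runs through the eigenvalues of $\nabla^2\Phi$. They are all less than $T/t_0=\frac54$. Some are negative, because $t_0<T_*<T$.

Let $\hat G$ be the convex envelope of $G$. Thus $\hat G(x)$ is the infimum of $\sum p_iG(x_i)$ over all convex combinations $x=\sum p_ix_i$. Translating all the $x_i$ by $\pm e$ shows that
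\[
0\le\hat G(x+e)+\hat G(x-e)-2\hat G(x)\le\tfrac54|e|^2 ,
\]
so $\hat G\in C^1$. Define $\delta=(G-\hat G)/s\ge0$. It is not identically zero, since $G$ is not convex. It is periodic, since a lattice translation changes $G$ by an affine function. By the convexity of $\hat G$,
\[
0\le s\delta(x+e)\le s\delta(x)+s\nabla\delta(x)\cdot e+\tfrac58|e|^2 .
\]
The choice $e=-\frac45s\nabla\delta(x)$ gives \eqref{delta}.

The function $\hat\psi=\psi(t_0)-\delta=(\hat G-\frac12|x|^2)/s$ satisfies $\nabla^2\hat\psi\ge-s^{-1}\mathrm{Id}$. The functions $G$ and $\hat G$ have the same Legendre transform, so
\[
\min_{x'}\Big(\hat\psi(x')+\frac{|x-x'|^2}{2s}\Big)=\min_{x'}\Big(\psi(t_0,x')+\frac{|x-x'|^2}{2s}\Big)=\psi(T,x).
\]
Let $\hat\psi_\alpha$ be a mollification of $\hat\psi$ at scale $\alpha$, and set $\Psi(t_0)=(1-\alpha)\hat\psi_\alpha+\nu/2$. For small $\alpha>0$ this is within $\nu/4$ of $\hat\psi+\nu/2$ in $C^1$. The eigenvalues $\lambda$ of its Hessian are at least $-(1-\alpha)/s$. Hence the solution $\Psi$ of \eqref{HJ} is smooth on $[t_0,T]$, and the eigenvalues of its Hessian satisfy
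\[
\frac{\lambda}{1+(t-t_0)\lambda}\ge-\frac1{T-t}.
\]
Finally, the Hopf--Lax formula gives $\Psi(T)\ge\psi(T)+\nu/4$.
\end{proof}

\begin{proof}[Proof of \eqref{Rprime}]
The definition of $\beta$ gives $D\nabla\zeta=\nabla^2\zeta\,q-\nabla\beta$. By \eqref{momentum} with $\xi=\nabla\zeta$,
\[
\frac d{dt}\int\big(\tfrac12|\nabla\zeta|^2-u\cdot\nabla\zeta\big)\,dm=-\int\big(\nabla^2\zeta(q,q)-q\cdot\nabla\beta+P\Delta\zeta\big)\,dm .
\]
The definition of $\kappa$ gives $D\beta=q\cdot\nabla\beta+\kappa-\beta\Delta\zeta$ and
\[
\frac d{dt}\,\frac12\int(\beta^+)^2dx=\int\beta^+\kappa\,dx-\frac12\int(\beta^+)^2\Delta\zeta\,dx .
\]
Since $E$ is constant and $\int\kappa\,dm=\int\ell\kappa\,dx$, we obtain
\[
\begin{split}
\tilde R'={}&-\int\nabla^2\zeta(q,q)\,dm-\int(P-\beta)\Delta\zeta\,dm\\
&-\frac12\int(\beta^+)^2\Delta\zeta\,dx+\int(\beta^+-\ell)\,\kappa\,dx .
\end{split}
\]
Writing $P-\beta=(P-gy)+(Y-\beta)$ and using \eqref{e} yields \eqref{Rprime}.
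\end{proof}

\end{document}
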